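\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{que}[thm]{Question}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\pfaff}{\R_{\mathrm{Pfaff}}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\dist}{dist}

\title{A sharp theorem of the complement and the Pfaffian closure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
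Binyamini, Novikov and Zak proved that every presharp o-minimal structure reduces to a sharply o-minimal structure with sharp cellular decomposition. Their hypothesis bounds the number of connected components of sets defined by arbitrary first order formulae. We reach the same conclusion from a bound for systems of equations alone. In particular, a family of continuous functions generates a sharply o-minimal structure if and only if it satisfies a polynomial bound of Khovanskii type. Neither o-minimality nor differentiability is assumed.

We deduce that the Pfaffian closure of any sharply o-minimal structure is sharply o-minimal. We also show that the structure generated by the unrestricted Pfaffian functions is sharply o-minimal with sharp derivatives, so that Wilkie's conjecture holds for all of its definable sets.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Notation}
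We write $\pi_n$ for the projection to the first $n$ coordinates, $\Gamma_f$ for the graph of $f$, and $X_x$ for the fiber of $X$ over $x$. The boundary of $X$ is $\bd X$, its frontier is $\partial X=\overline X\setminus X$, and its open $\eta$-neighborhood is $N_\eta(X)$. All structures expand the real field, and definability allows real parameters. Formats, degrees and ambient dimensions are positive integers, and constant polynomials are given degree $1$.

The symbols $O_\cF(1)$ and $\poly_\cF(D)$ stand for upper bounds given by a constant and by a polynomial in $D$, both depending only on $\cF$ once the structure or family under discussion is fixed. \emph{Complexity $(\cF,D)$} means format $\cF$ and degree $D$. If the input of a construction has complexity $(\cF,D)$, we say that the output has \emph{controlled complexity} if it has complexity $(O_\cF(1),\poly_\cF(D))$. Such a bound is independent of all real parameters, and it survives $O_\cF(1)$ iterations.

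\subsection{About this paper}
Sharp o-minimality asks that the number of connected components of a definable set be polynomial in its degree when its format is fixed. The main theorem of Binyamini, Novikov and Zak \cite{BNZ} says that a weak form of the axioms, called presharpness, suffices to obtain the strong form together with sharp cellular decomposition, after a change of filtration. To apply it one must already have polynomial bounds for formulae with negations and alternating quantifiers. In examples, what one usually has is a Bezout-type bound for systems of equations.

\begin{que}\label{que}
Does a polynomial bound on the number of connected components of systems of equations imply sharp o-minimality with sharp cellular decomposition?
\end{que}

The model case is that of Pfaffian functions, where the bound is due to Khovanskii \cite{Kh}. Binyamini and Vorobjov \cite{BV} gave a positive answer for \emph{restricted} Pfaffian functions. Recently Binyamini, Carmon and Novikov \cite{BCN} proved that $\cS(\exp)$ is sharply o-minimal and satisfies Wilkie's conjecture, when $\cS$ is an analytically generated sharply o-minimal structure with sharp cellular decomposition containing $\exp|_{[0,1]}$. This covers $\R_{\exp}$. For the structure $\pfaff$ generated by the unrestricted Pfaffian functions, effective bounds were known \cite{BS,BJST}, but sharp o-minimality has remained a conjecture; see \cite[Appendix A.2]{Cost}.

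We answer Question \ref{que} positively for arbitrary continuous functions. Our main theorem contains that of \cite{BNZ}, and its proof does not use it. It applies to $\pfaff$ and to the Pfaffian closure of every presharp structure. Like \cite{BNZ}, we construct a new filtration. We do not decide whether every sharp filtration itself has sharp cellular decomposition.

\subsection{Sharply o-minimal structures}
We recall the definitions of \cite{BNZ}, in a form that allows for sets not yet known to be definable.

\begin{defi}
An \emph{FD-family} $\cX=\{\cX_{\cF,D}\}$ consists of collections $\cX_{\cF,D}$ of subsets of the spaces $\R^n$, $n\le\cF$, increasing in both indices. We write $\cX\le\cX'$ if $\cX_{\cF,D}\subset\cX'_{O_\cF(1),\poly_\cF(D)}$ for all $\cF,D$, and call the families \emph{equivalent} if also $\cX'\le\cX$. An \emph{FD-filtration} on a structure is an FD-family whose members are exactly the definable sets.
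\end{defi}

\begin{defi}
An FD-filtration $\Omega$ on an o-minimal structure $\cS$ is \emph{sharp}, and $(\cS,\Omega)$ is \emph{\#o-minimal}, if the following hold.
\begin{enumerate}[(S1)]
\item A subset of $\R$ in $\Omega_{\cF,D}$ has $\poly_\cF(D)$ connected components.
\item If $A\subset\R^n$ is in $\Omega_{\cF,D}$, then $A^c,\pi_{n-1}(A)\in\Omega_{\cF,D}$ and $A\times\R,\R\times A\in\Omega_{\cF+1,D}$.
\item If $A_i\subset\R^n$ is in $\Omega_{\cF,D_i}$ for $i=1,\dots,k$, then $\bigcup A_i,\bigcap A_i\in\Omega_{\cF,\sum D_i}$.
\item $\{P=0\}\in\Omega_{n,\deg P}$ for every $P\in\R[x_1,\dots,x_n]$.
\end{enumerate}
It is \emph{presharp} if these hold with $k=2$ in (S3) and with format $\cF+1$ in all conclusions of (S2) and (S3). It has \emph{sharp cellular decomposition} (\#CD) if any $k$ subsets of $\R^n$ in $\Omega_{\cF,D}$ admit a compatible cylindrical decomposition into $\poly_\cF(D,k)$ cells, each in $\Omega_{O_\cF(1),\poly_\cF(D)}$.
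\end{defi}

We use two facts about presharp structures from \cite[Sections 1 and 4]{BNZ}. A formula of length $O_\cF(1)$ with atoms in $\Omega_{\cF,D}$ defines a set of controlled complexity. A set in $\Omega_{\cF,D}$, of any ambient dimension, has $\poly_\cF(D)$ connected components. For basic o-minimality we refer to \cite{vdD}.

\subsection{Khovanskii families}
\begin{defi}
Let $\cX$ be an FD-family. A \emph{basic set} of complexity $(\cF,D)$ is a set
\[
(X_1\times\dots\times X_k\times\R^m)\cap\{P=0\}\subset\R^\ell,
\]
where $k,m\ge0$, $\ell\le\cF$, $X_i\in\cX_{\cF,D}$, and $P$ is a polynomial of degree at most $D$. We call $\cX$ a \emph{Khovanskii family} if every such set has $\poly_\cF(D)$ connected components. An \emph{existential set} of complexity $(\cF,D)$ is a subset of $\R^n$, $n\le\cF$, that is a union of at most $D$ linear images of basic sets of complexity $(\cF,D)$.
\end{defi}

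Every presharp filtration is a Khovanskii family, by the two facts above. We begin with a simple form of the main result.

\begin{thm}\label{thm:simple}
Let $\cX$ be an FD-family of graphs of continuous functions $\R^n\to\R$, and let $\cS$ be the structure they generate. Then $\cX$ is a Khovanskii family if and only if $\cS$ is o-minimal and has a sharp filtration $\Omega$ with \#CD such that $\cX\le\Omega$.
\end{thm}

The full statement also accommodates partial functions and leaves of foliations.

\begin{thm}\label{thm:main}
For every Khovanskii family $\cX$ there is a \#o-minimal structure $(\cS(\cX),\Omega)$ with \#CD and with the following properties.
\begin{enumerate}
\item Let $U\subset\R^n$ be open, with $\bd U$ contained in a nowhere dense existential set of complexity $(\cF,D)$. Then $\overline U\in\Omega_{O_\cF(1),\poly_\cF(D)}$.
\item A Hausdorff limit of compact sets in $\Omega_{\cF,D}$ lies in $\Omega_{O_\cF(1),\poly_\cF(D)}$.
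\item The restriction of $\Omega$ to any reduct of $\cS(\cX)$ is sharp and has \#CD.
\item If $\Omega^0$ is a presharp filtration on some structure and $\Omega^0\le\cX$, then $\Omega^0\le\Omega$.
\end{enumerate}
\end{thm}

For $\cX=\Omega^0$, items (3) and (4) give the main theorem of \cite{BNZ}. The proof also has a qualitative consequence.

\begin{cor}\label{cor:C0}
Let $\mathcal G$ be a set of continuous functions $\R^n\to\R$, with $n$ varying. Suppose that for all $f_1,\dots,f_k\in\mathcal G$ and all $m,d$, the number of connected components of $(\Gamma_{f_1}\times\dots\times\Gamma_{f_k}\times\R^m)\cap\{P=0\}$ is bounded as $P$ ranges over the polynomials of degree at most $d$. Then $\mathcal G$ generates an o-minimal structure.
\end{cor}

For $C^\infty$ functions this is a form of Wilkie's theorem of the complement \cite{Wi}. Karpinski and Macintyre \cite{KM} weakened the smoothness hypothesis to the existence of $C^N$ descriptions for every $N$. We know of no earlier version for continuous functions. As in \cite{Wi}, no model completeness is asserted.

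\subsection{Pfaffian structures}
Let $\omega$ be a nowhere vanishing $C^1$ one-form on an open set $U\subset\R^n$, both definable in an o-minimal structure $\cS$. A \emph{Rolle leaf} of $\omega$ is a connected embedded $C^1$ hypersurface $L$, closed in $U$, such that $T_xL=\ker\omega(x)$ on $L$ and every $C^1$ curve $\gamma:[0,1]\to U$ with endpoints in $L$ satisfies $\omega(\gamma(t))\gamma'(t)=0$ for some $t$. Put $\cS_0=\cS$, and let $\cS_{i+1}$ be generated by $\cS_i$ and all Rolle leaves over $\cS_i$. The union of the $\cS_i$ is the \emph{Pfaffian closure} of $\cS$. It is o-minimal by Speissegger's theorem \cite{Sp}.

\begin{thm}\label{thm:closure}
Let $(\cS,\Omega^0)$ be presharp. The Pfaffian closure of $\cS$ has a sharp filtration $\Omega$ with \#CD such that $\Omega^0\le\Omega$. The Rolle leaves of forms in $\Omega^0_{\cF,D}$ lie in $\Omega_{O_\cF(1),\poly_\cF(D)}$. The same holds for the reduct generated by $\cS$ and any collection of Rolle leaves over $\cS$, with these leaves.
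\end{thm}

The graph of $\exp$ is a Rolle leaf of $dy-y\,dx$. Thus $\cS(\exp)$ is \#o-minimal with \#CD for \emph{every} presharp $\cS$. This removes the analytic hypotheses from the corresponding statement of \cite{BCN}. We do not recover the preparation theorems of that paper, or its counting theorem for general analytically generated $\cS$.

A \emph{Pfaffian function} of complexity $(\cF,D)$ on an open box $B\subset\R^n$, possibly unbounded, is a function $Q(x,f_1,\dots,f_r)$. Here $n+r<\cF$, the $f_i$ are analytic on $B$ with $\partial f_i/\partial x_j=P_{ij}(x,f_1,\dots,f_i)$, and $Q,P_{ij}$ are polynomials of degree at most $D$. Nothing is assumed at the boundary of $B$. These functions generate $\pfaff$.

A filtration has \emph{sharp derivatives} if, for every $f:\R^n\to\R$ of complexity $(\cF,D)$ and every multi-index $\alpha$, the derivative $f^{(\alpha)}$ has complexity $(O_\cF(1),\poly_\cF(D,|\alpha|))$. Its domain is the set of points near which $f$ is $C^{|\alpha|}$.

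\begin{thm}\label{thm:pfaff}
The structure $\pfaff$ has a sharp filtration $\Omega$ with \#CD and sharp derivatives, in which Pfaffian functions of complexity $(\cF,D)$ have controlled complexity.
\end{thm}

Let $X^{\mathrm{trans}}$ be the set $X$ with all its connected semialgebraic subsets of positive dimension removed. Let $X^{\mathrm{trans}}(g,H)$ be its set of algebraic points of degree at most $g$ and height at most $H$. By \cite[Theorem 1]{BNZ2}, the following bound holds in every \#o-minimal structure with \#CD and sharp derivatives.

\begin{cor}[Wilkie's conjecture for $\pfaff$]
If $X$ is definable in $\pfaff$ and $X\in\Omega_{\cF,D}$, then $\#X^{\mathrm{trans}}(g,H)\le\poly_\cF(D,g,\log H)$.
\end{cor}

\subsection{The method and its sources}
The idea of controlling complements by trapping boundaries in nowhere dense sets, built without complementation, comes from Charbonnel \cite{Ch} and Wilkie \cite{Wi}. Limits of Pfaffian sets were used for related purposes by Gabrielov \cite{Ga} and by Lion and Speissegger \cite{LS}. Lemma \ref{lem:vit} is Vitushkin's grid argument; see \cite{YC}. The treatment of sets in pairs and the passage to the exact axioms in Section \ref{sec:main} follow \cite{BV,BNZ}.

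Three points are specific to our argument. The boundary of a projection is located by short vertical chords instead of critical points, so no derivatives are needed. The complement of a subset of $\R^n$ is built in $n+1$ steps, without enumerating the points of any fiber, so its format does not depend on the degree. Finally, our notion of complexity passes unchanged to connected components, whose complexity is the obstruction to \#CD identified in \cite{BNZ}.

\subsection{Structure of this paper}
Section \ref{sec:limits} develops a dimension theory for Hausdorff limits of existential sets. Section \ref{sec:tame} constructs $\cS(\cX)$ and proves closure under complements. Section \ref{sec:main} proves Theorems \ref{thm:simple} and \ref{thm:main} and Corollary \ref{cor:C0}. Theorems \ref{thm:closure} and \ref{thm:pfaff} are proved in Sections \ref{sec:closure} and \ref{sec:der}.

\section{Limit sets}\label{sec:limits}
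Fix a Khovanskii family $\cX$. An existential set of complexity $(\cF,D)$ has $\poly_\cF(D)$ components, and a union of existential sets of complexities $(\cF,D_i)$ has complexity $(\cF,\sum D_i)$.

Linear images, products and intersections of two existential sets are existential of controlled complexity. Indeed, a product of basic sets is basic up to a permutation of coordinates, and two linear images are intersected by imposing $|L_1v_1-L_2v_2|^2=0$ on the product. The sets $\{P\ge0\}$ and $\{P>0\}$ are projections of $\{P=s^2\}$ and $\{Ps^2=1\}$. Hence boxes and balls are existential, and $N_\eta(W)=W+N_\eta(0)$ is existential of controlled complexity if $W$ is existential.

Convergence of compact sets refers to the Hausdorff metric, with $\emptyset$ as an isolated point. Every uniformly bounded sequence has a convergent subsequence. A bounded increasing sequence converges to the closure of its union, and a decreasing one to its intersection.

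\begin{defi}
A compact set $Z\subset\R^n$ is a \emph{limit set} of complexity $(\cF,D)$ if for every $\eta>0$ there is an existential set $W$ of complexity $(\cF,D)$ with $W\subset N_\eta(Z)$ and $Z\subset N_\eta(W)$.
\end{defi}

For example, the closure of a bounded existential set is a limit set.

\begin{lem}\label{lem:limit}
A limit set of complexity $(\cF,D)$ has $\poly_\cF(D)$ components, and a Hausdorff limit of such sets is again one. A finite union of limit sets of complexities $(\cF,D_i)$ has complexity $(\cF,\sum D_i)$. Linear images, products and intersections of two limit sets are limit sets of controlled complexity.
\end{lem}
\begin{proof}
If $Z$ is a union of $m$ disjoint nonempty compact sets, a fine approximation of $Z$ has at least $m$ components. This proves the first claim. Among the others only intersections need comment. If $W,W'$ approximate $Z,Z'$ within $\eta$, then
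\[
Z\cap Z'\subset N_\eta(W)\cap N_\eta(W')\subset N_{2\eta}(Z)\cap N_{2\eta}(Z').
\]
The middle set is existential of controlled complexity. By compactness, the last set lies in any given neighborhood of $Z\cap Z'$ when $\eta$ is small.
\end{proof}

For a nonempty compact set $Z$, let $\dim Z$ be the largest $d\ge0$ such that the projection of $Z$ to some $d$ coordinates has nonempty interior. Put $\dim\emptyset=-1$. Thus $Z\subset\R^n$ is nowhere dense exactly when $\dim Z<n$.

\begin{lem}\label{lem:vit}
Let $Z_k\to Z$, where the $Z_k$ are limit sets of a common complexity. If $\dim Z_k\le d$ for all $k$, then $\dim Z\le d$.
\end{lem}
\begin{proof}
After projecting to $d+1$ coordinates, it suffices to show that $Z\subset\R^n$ is nowhere dense if all $Z_k$ are. By Lemma \ref{lem:limit} there is a bound $\gamma$ for the number of components of $Z_k\cap H$, valid for all $k$ and all affine subspaces $H$.

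Suppose that $Z$ contains a cube, and divide it into $M^n$ equal closed cubes. For large $k$ the set $Z_k$ meets the interior of each of them. After a small translation of the grid this remains true, and no vertex lies in $Z_k$. In each small cube choose a face of least dimension that meets $Z_k$, the cube itself counting as a face. This face has positive dimension and $Z_k$ misses its relative boundary. So its relative interior contains a component of $Z_k\cap H$, where $H$ is its affine span.

At most $2^n(M+1)^{n-1}$ subspaces $H$ occur. Each is spanned by at most $\gamma$ of the chosen faces, and each face belongs to at most $2^n$ cubes. Hence $M^n\le4^n\gamma(M+1)^{n-1}$, which fails for large $M$.
\end{proof}

\begin{lem}\label{lem:fibers}
Let $Z\subset\R^d\times\R^m$ be a limit set with $\dim Z\le d$. There is $N$ such that $\#Z_u\le N$ for all $u$ outside a meager subset of $\R^d$.
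\end{lem}
\begin{proof}
Let $N$ bound the number of components of the fibers. If $\#Z_u>N$, some component of $Z_u$ is not a point. So the projection of $Z_u$ to some coordinate contains a nondegenerate closed interval with rational endpoints. For a fixed coordinate and interval, the set of such $u$ is closed. It has empty interior because $\dim Z\le d$.
\end{proof}

The next statement replaces the o-minimal frontier inequality.

\begin{prop}\label{prop:frontier}
Let $Z$ be a nonempty limit set, and let $S\subset Z$ be a compact set with empty interior relative to $Z$. Then $\dim S<\dim Z$.
\end{prop}
\begin{proof}
Let $d=\dim Z$. If $d=0$, then $Z$ is finite and $S$ is empty. Let $d\ge1$, and suppose that the projection of $S$ to some $d$ coordinates, say the first ones, contains a closed cube $B$.

Let $E_{m,\eta}$ be the set of $u\in B$ such that $Z_u$ contains $m$ points at mutual distances at least $\eta$. It is a limit set whose complexity does not depend on $\eta$. We have $E_{1,\eta}=B$, and by Lemma \ref{lem:fibers} all $E_{N+1,\eta}$ are nowhere dense. Take the largest $m$ such that some $E_{m,\eta}$ has nonempty interior. By Lemma \ref{lem:vit}, the closure of the increasing union $\bigcup_kE_{m+1,1/k}$ is nowhere dense. Hence there is an open box $B'\subset B$ over which every fiber of $Z$ consists of exactly $m$ points, at mutual distances at least $\eta$.

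Fix $u_0\in B'$. As $Z$ is compact, we may shrink $B'$ so that all these fibers lie in the disjoint closed balls of radius $\eta/3$ around the points of $Z_{u_0}$. Each ball contains at most one point of $Z_u$, and therefore exactly one, say $s_i(u)$. The maps $s_i$ are bounded with closed graphs, so they are continuous. The relatively closed sets $\{u\in B':(u,s_i(u))\in S\}$ cover $B'$, so one of them contains an open box. The graph of $s_i$ over this box is open in $Z$ and contained in $S$, a contradiction.
\end{proof}

\section{Tame sets and their complements}\label{sec:tame}

\subsection{Walls}
\begin{defi}
A \emph{wall} is a nowhere dense limit set. A bounded open set is \emph{walled} of complexity $(\cF,D)$ if its boundary is contained in a wall of complexity $(\cF,D)$.
\end{defi}

Open balls and cubes are walled. Finite unions and intersections of walled sets of complexities $(\cF,D_i)$ are walled of complexity $(\cF,\sum D_i)$, since the union of the walls contains the boundary. Products of two walled sets, and images under invertible linear maps, are walled of controlled complexity. The key point is that the same holds for projections.

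\begin{prop}\label{prop:proj}
If $U\subset\R^{n+1}$ is walled, then $\pi_n(U)$ is walled of controlled complexity.
\end{prop}
\begin{proof}
Let $Z\supset\bd U$ be a wall, and define
\begin{gather*}
\Delta=\{(x,\delta):\delta\ge0,\ (x,y)\in Z\text{ and }(x,y+\delta)\in Z\text{ for some }y\},\\
\Delta^+=\overline{\Delta\cap\{\delta>0\}},\qquad\Sigma=\{x:(x,0)\in\Delta^+\}.
\end{gather*}
These are limit sets of controlled complexity, $\Delta^+$ being the limit of $\Delta\cap\{\delta\ge1/k\}$. By Lemma \ref{lem:fibers}, $Z_x$ is finite for a dense set of $x$, and then so is $\Delta_x$. Thus $\dim\Delta^+\le n$. The set $\Sigma\times\{0\}$ has empty interior in $\Delta^+$, so $\dim\Sigma<n$ by Proposition \ref{prop:frontier}. Hence $\Sigma$ is a wall.

We claim that $\bd\pi_n(U)\subset\Sigma$. Let $x_0\in\overline{\pi_n(U)}\setminus\Sigma$. There is $\eta>0$ such that for all $x$ near $x_0$, distinct points of $Z_x$ are at least $\eta$ apart. Choose $x_k\in\pi_n(U)$ tending to $x_0$, and a component $(a_k,b_k)$ of $U_{x_k}$. Its endpoints lie in $Z_{x_k}$, so $b_k-a_k\ge\eta$ for large $k$. Along a subsequence $a_k\to a$ and $b_k\to b>a$. Since $Z_{x_0}$ is finite, we can choose $y\in(a,b)\setminus Z_{x_0}$. Then $(x_0,y)\in\overline U\setminus\bd U=U$. So $x_0$ lies in the open set $\pi_n(U)$ and not on its boundary.
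\end{proof}

Consequently, the image of a walled set under a surjective linear map is walled of controlled complexity. In particular this holds for $N_\eta(U)$, the image of $U\times N_\eta(0)$ under addition.

\subsection{Admissible compact sets}
\begin{defi}
A compact set $C$ is \emph{admissible} of complexity $(\cF,D)$ if every neighborhood of $C$ contains a walled set $U\supset C$ of complexity $(\cF,D)$.
\end{defi}

\begin{lem}\label{lem:adm}
Let $C,C',C_k$ be admissible of complexity $(\cF,D)$.
\begin{enumerate}[(a)]
\item Finite unions and intersections of admissible sets of complexities $(\cF,D_i)$ are admissible of complexity $(\cF,\sum D_i)$.
\item A relatively clopen subset of $C$ is admissible of complexity $(\cF,D)$.
\item The product $C\times C'$, images of $C$ under surjective linear maps, and closures of walled sets are admissible of controlled complexity.
\item If $C_k\to K$, then $K$ is admissible of controlled complexity.
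\item The difference $C\setminus C'$ is the union of an increasing sequence of admissible sets of controlled complexity.
\item The boundary of $C$ lies in a wall of controlled complexity.
\end{enumerate}
\end{lem}
\begin{proof}
For (a) and (c), apply the same operation to small walled neighborhoods. For the closure of a walled set $U$ use the sets $N_\eta(U)$.

(b) Let $V,V'$ be small disjoint open neighborhoods of the clopen subset and of the rest of $C$. Take a walled set $U$ with $C\subset U\subset V\cup V'$. Then $\bd(U\cap V)\subset\bd U$.

(c) was treated above, so we turn to (d). Given $\eta$, take $k$ with $C_k$ at Hausdorff distance less than $\eta$ from $K$, and a walled set $U$ with $C_k\subset U\subset N_\eta(C_k)$. Then $K\subset N_\eta(U)\subset N_{3\eta}(K)$.

(e) Choose walled sets $U_k\supset C'$ with $\overline{U_{k+1}}\subset U_k\subset N_{1/k}(C')$, and an open ball $B\supset C$. The set $V_k=B\setminus\overline{U_k}$ is walled, as its boundary lies in $\bd B\cup\bd U_k$. The admissible sets $C\cap\overline{V_k}$ increase to $C\setminus C'$.

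(f) Choose walled sets $U_k$ with $C\subset U_k\subset N_{1/k}(C)$, and walls $Z_k\supset\bd U_k$. After intersecting with a fixed large cube and passing to a subsequence, $Z_k\to Z$. By Lemmas \ref{lem:limit} and \ref{lem:vit}, $Z$ is a wall. A ball around $x\in\bd C$ contains the point $x\in U_k$ and, for large $k$, a point outside $U_k$. It therefore meets $Z_k$ for large $k$, and so $x\in Z$.
\end{proof}

\begin{lem}\label{lem:admdim}
Lemma \ref{lem:vit} and Proposition \ref{prop:frontier} hold with admissible sets in place of limit sets.
\end{lem}
\begin{proof}
Let $C$ be admissible with $\dim C\le d$, and let $Q\supset C$ be a closed cube. For each set $I$ of $d+1$ coordinates, the projection $\pi_I(C)$ is admissible and equal to its boundary, so it lies in a wall $Z_I$. Then $Z=Q\cap\bigcap_I\pi_I^{-1}(Z_I)$ is a limit set of controlled complexity, with $C\subset Z$ and $\dim Z\le d$.

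For the first statement, enclose each term of the sequence in this way, using one cube $Q$, and pass to a convergent subsequence. For the second, take $d=\dim C$ and note that a subset of $C$ with empty interior in $C$ has empty interior in $Z$.
\end{proof}

\subsection{The complement}
\begin{defi}
A set is \emph{tame} of complexity $(\cF,D)$ if it is the union of an increasing sequence of admissible sets of complexity $(\cF,D)$. We denote the collection of these sets by $\cT_{\cF,D}$.
\end{defi}

\begin{lem}\label{lem:tame}
\leavevmode
\begin{enumerate}[(a)]
\item Finite unions and intersections of sets in $\cT_{\cF,D_i}$ lie in $\cT_{\cF,\sum D_i}$. A relatively clopen subset of a set in $\cT_{\cF,D}$ lies in $\cT_{\cF,D}$. Products of two tame sets and surjective linear images of tame sets are tame of controlled complexity.
\item The closure of a bounded tame set is admissible of controlled complexity.
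\item A subset of $\R$ in $\cT_{\cF,D}$ has $\poly_\cF(D)$ components.
\item If $U$ is open and $\bd U$ lies in a nowhere dense existential set $W$, then $\overline U$ is tame of controlled complexity.
\item If $f:\R^n\to\R$ is continuous and $\Gamma_f$ is existential, then $\Gamma_f$ is tame of controlled complexity. So are $\R^n$, $\{P=0\}$ and $\{P>0\}$, for a polynomial $P$ of degree at most $D$ in at most $\cF$ variables.
\end{enumerate}
\end{lem}
\begin{proof}
Item (a) follows from Lemma \ref{lem:adm}(a)--(c), applied termwise, and (b) follows from Lemma \ref{lem:adm}(d).

(c) A wall in $\R$ has $\poly_\cF(D)$ points, so the bound holds for admissible sets by Lemma \ref{lem:adm}(f). An increasing union of sets with at most $N$ components has at most $N$ components.

(d) Let $B_k$ be the open ball of radius $k$ around $0$. The boundary of $U\cap B_k$ lies in the wall $\overline{W\cap B_k}\cup\bd B_k$. The closures of the sets $U\cap B_k$ increase to $\overline U$.

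(e) Apply (d) to $\{t>f(x)\}$ and $\{t<f(x)\}$, and intersect the closures. In particular graphs of polynomials are tame. The remaining sets are projections of $\Gamma_0$, of $\Gamma_P\cap\Gamma_0$ and of $\{Ps^2=1\}$.
\end{proof}

Let $\tau:\R^n\to(-1,1)^n$ be the homeomorphism whose inverse is $y\mapsto y/(1-y^2)$ in each coordinate. Its graph is tame. So $\tau$ and $\tau^{-1}$ preserve tameness, with controlled complexity.

\begin{thm}\label{thm:compl}
The complement of a tame set is tame of controlled complexity.
\end{thm}
\begin{proof}
Using $\tau$, it suffices to treat $Q\setminus A$, where $Q=[-1,1]^n$ and $A\subset Q$ is tame. Write $A$ as an increasing union of admissible sets $C_k$. Starting from $S_0=Q$, define
\[
T_j=\bigcap_k\overline{S_j\setminus C_k},\qquad S_{j+1}=\overline{T_j\cap A}\qquad(0\le j\le n).
\]
If $S_j$ is admissible, so is each $\overline{S_j\setminus C_k}$, by Lemmas \ref{lem:adm}(e) and \ref{lem:tame}(b). The set $T_j$ is the Hausdorff limit of these sets, and $S_{j+1}$ is the Hausdorff limit of the sets $T_j\cap C_k$. Since $n\le\cF$, all the $S_j$ and $T_j$ are admissible of controlled complexity.

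We have $S_j\supset T_j\supset S_{j+1}$. A point of $S_j\setminus T_j$ lies in some $C_k$, and hence in $A$. On the other hand $T_j\setminus S_{j+1}$ is disjoint from $A$.

The set $T_j\cap C_k$ has empty interior in $S_j$. Indeed, a relatively open subset of $S_j$ contained in $C_k$ misses $\overline{S_j\setminus C_k}$, which contains $T_j$. If $S_j\ne\emptyset$, Lemma \ref{lem:admdim} gives first $\dim(T_j\cap C_k)<\dim S_j$ for all $k$, and then $\dim S_{j+1}<\dim S_j$. Therefore $S_{n+1}=\emptyset$, and
\[
Q\setminus A=\bigcup_{j=0}^n(T_j\setminus S_{j+1}).
\]
This set is tame of controlled complexity by Lemmas \ref{lem:adm}(e) and \ref{lem:tame}(a).
\end{proof}

By Lemma \ref{lem:tame} and Theorem \ref{thm:compl}, the tame sets are the definable sets of an o-minimal structure. This is our $\cS(\cX)$, and $\cT$ is an FD-filtration on it. A formula of length $O_\cF(1)$ with atoms in $\cT_{\cF,D}$ defines a set of controlled complexity. A definable set has finitely many components, so they are relatively clopen. Thus the components of a set in $\cT_{\cF,D}$ lie in $\cT_{\cF,D}$.

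\section{Proof of the main results}\label{sec:main}

\subsection{Sharp cellular decomposition}
\begin{prop}\label{prop:CD}
The filtration $\cT$ has \#CD. The cells of a decomposition compatible with $X_1,\dots,X_k$ can be chosen definable in the structure generated by these sets.
\end{prop}
\begin{proof}
We use induction on the ambient dimension. In $\R$ the claim follows from Lemma \ref{lem:tame}(c). Let $X_1,\dots,X_k\subset\R^{n+1}$ lie in $\cT_{\cF,D}$, and put
\[
Y_i=\{(x,y)\in\R^n\times\R:y\in\bd((X_i)_x)\}.
\]
This set has controlled complexity, and its fibers have $\poly_\cF(D)$ points.

Fix $i\le j$ and put $Y=Y_i\cup Y_j$. For a definable set $S\subset\R^n$, call $x\in S$ \emph{good} if there is $\delta>0$ such that the following hold over $S'=S\cap N_\delta(x)$.
\begin{enumerate}[(i)]
\item The fibers of $Y$ vary continuously in the Hausdorff metric, and distinct points of a fiber are at least $\delta$ apart.
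\item Each of $X_i,X_j$ meets each of $(S'\times\R)\cap Y$ and $(S'\times\R)\setminus Y$ in a relatively clopen subset.
\end{enumerate}
The set $S^\flat$ of points of $S$ that are not good is defined by a formula of length $O_n(1)$.

We claim that $\dim S^\flat<\dim S$ if $S\neq\emptyset$. Take an ordinary cellular decomposition compatible with $X_i$, $X_j$, $Y$ and $S\times\R$. Outside a set of smaller dimension, $S$ coincides locally with a single base cell $C$. Over $C$ the set $Y$ is a union of graph cells, which gives (i) locally, and each of these is compatible with $X_i$ and $X_j$. Consider a component of $(C\times\R)\setminus Y$. Each of its fibers is an interval contained in, or disjoint from, the corresponding fiber of $X_i$. The alternative is the same for all fibers, because the component contains a cell projecting onto $C$. The same applies to $X_j$, so (ii) holds and the claim follows.

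Put $S_0=\R^n$ and $S_{t+1}=S_t^\flat$, so that $S_{n+1}=\emptyset$. Apply the inductive hypothesis to the sets $S_t$ for all pairs $i\le j$. There are $O_n(1)\,k^2$ of them, and their complexity is controlled independently of $k$. Let $C$ be one of the resulting cells. For each pair, $C$ lies in some $S_t\setminus S_{t+1}$. By (i) and connectedness, $Y_i\cup Y_j$ is over $C$ a union of disjoint graphs of continuous functions, which we call sections.

It follows that the sections of all the $Y_i$ over $C$ are pairwise equal or disjoint. There are $k\poly_\cF(D)$ of them. They cut $C\times\R$ into cells, which are compatible with every $X_i$ by (ii) for the pair $(i,i)$. Each section is a component of some $Y_i\cap(C\times\R)$, so it has controlled complexity. Each cell is defined from $C$ and at most two sections. Finally, every set in this construction is first order definable from the $X_i$, a section being the $m$-th point of the fiber for some $m$.
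\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\Omega$ be the smallest FD-filtration containing $\cT$ and satisfying (S2)--(S4). We show that $\Omega\le\cT$, by the structure tree argument of \cite[Section 5]{BNZ}.

A set $A\in\Omega_{\cF,D}$ is the value of an expression in the operations of (S2) and (S3), whose leaves are tame sets or zero sets of polynomials. The degrees of the leaves add up to at most $D$. The format of any leaf, plus the number of multiplications by $\R$ above it, is at most $\cF$. The operation $X\mapsto\R\times X$ commutes with all the others, so we can move it to the leaves. We obtain an expression with at most $D$ leaves, tame of controlled complexity, in which all sets have ambient dimension at most $\cF$.

Multiply each leaf on the right by a power of $\R$ to place it in $\R^\cF$, and apply Proposition \ref{prop:CD}. The decomposition induces one of each $\R^m$, $m\le\cF$. Being a union of cells of these decompositions is preserved by Boolean operations, by projections and by $X\mapsto X\times\R$. So $A$ is a union of $\poly_\cF(D)$ cells of controlled complexity, and $A\in\cT_{O_\cF(1),\poly_\cF(D)}$.

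Thus $\Omega$ and $\cT$ are equivalent. In particular $\Omega$ satisfies (S1) and has \#CD. Item (1) is Lemma \ref{lem:tame}(d). Item (2) follows from Lemmas \ref{lem:tame}(b) and \ref{lem:adm}(d). Item (3) follows from the last assertion of Proposition \ref{prop:CD}.

For (4), let $C\in\Omega^0_{\cF,D}$ be closed and nonempty. The graph of $\dist(\cdot,C)$ has controlled complexity in $\Omega^0$, hence in $\cX$, and hence in $\cT$ by Lemma \ref{lem:tame}(e). So does the zero set $C$ of this function. For general $A\in\Omega^0_{\cF,D}$, write $A=\overline A\setminus\partial A$ and use induction on $\dim A\le\cF$. \qed

\subsection{Proofs of Theorem \ref{thm:simple} and Corollary \ref{cor:C0}}
If $\cX$ is a Khovanskii family of graphs of continuous functions, then $\cX\le\cT$ by Lemma \ref{lem:tame}(e). So $\cS$ is a reduct of $\cS(\cX)$, and Theorem \ref{thm:main}(3) applies. Conversely, if $\cX\le\Omega$ with $\Omega$ sharp, then basic sets have controlled complexity in $\Omega$, and so have $\poly_\cF(D)$ components.

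For the corollary we may assume that $\mathcal G$ is finite. Let $\cX_{\cF,D}$ consist of the graphs of its members that have ambient dimension at most $\cF$. The number of components of a basic set is then bounded by some function of $(\cF,D)$. Sections \ref{sec:limits} and \ref{sec:tame} remain valid with such functions in place of polynomials. They show that the tame sets form an o-minimal structure containing the graphs. \qed

\section{The Pfaffian closure}\label{sec:closure}
We first need a polynomial version of Khovanskii's finiteness theorem for Rolle leaves. The proof is the usual Khovanskii--Rolle induction, as in \cite{Sp}, with attention to complexity.

\begin{lem}\label{lem:rolle}
Let $(\cS,\Omega^0)$ be presharp, and let $A\subset\R^n$ lie in $\Omega^0_{\cF,D}$. Let $L_1,\dots,L_q\subset\R^n$, with $q\le\cF$, be Rolle leaves of forms $\omega_j\in\Omega^0_{\cF,D}$. Then $A\cap L_1\cap\dots\cap L_q$ has $\poly_\cF(D)$ components.
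\end{lem}
\begin{proof}
We may assume that $A$ lies in the domains of all the forms. We use induction on $d+q$, where $d=\dim A$. The induction has depth at most $2\cF$, and each step uses $O_\cF(1)$ sets defined by formulae of length $O_\cF(1)$. If $q=0$ or $d\le0$, the bound for definable sets applies.

Consider the points near which $A$ is a $d$-dimensional $C^1$ manifold on whose tangent spaces every subfamily of the $\omega_j$ has constant rank. The remaining points form a set of smaller dimension, which is handled by induction. Splitting according to the ranks, we may assume that $A$ is a $C^1$ manifold and that all these ranks are constant. For $J\subset\{1,\dots,q\}$ put $M_J=A\cap\bigcap_{j\in J}L_j$, and let $M=M_{\{1,\dots,q\}}$. If the $\omega_j$, $j\in J$, are independent on $TA$, then $M_J$ is a $C^1$ manifold of dimension $d-|J|$, or is empty.

\emph{Case 1: the forms are dependent on $TA$.} Choose $J$ indexing a basis of their span, so $|J|<q$. Every $\omega_i$ vanishes on $TM_J$. The set $M_J\cap L_i$ is closed in $M_J$, and we claim that it is open. Locally $L_i$ is a graph $y=g(z)$, and $\omega_i$ is proportional to $dy-b(z,y)\cdot dz$ with $b$ of class $C^1$. Along a $C^1$ curve $(z(t),y(t))$ in $M_J$ starting on $L_i$, both $y(t)$ and $g(z(t))$ solve $y'=b(z(t),y)\cdot z'(t)$, so they agree. Thus $M$ is a union of components of $M_J$, and induction applies.

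\emph{Case 2: the forms are independent and $q=d$.} Then $M_{\{1,\dots,q-1\}}$ is a curve on whose tangent lines $\omega_q$ does not vanish. By the Rolle property each of its components meets $L_q$ at most once, and induction applies.

\emph{Case 3: the forms are independent and $q<d$.} The frontier $\partial A$ is closed. Put $\theta(x)=1/\dist(x,\partial A)$, or $\theta=0$ if $\partial A=\emptyset$. For $a\in\R^n$, the function $\varphi_a(x)=|x-a|^2+\theta(x)$ attains a minimum on every nonempty relatively closed subset of $A$, in particular on every component of $M$.

Let $E$ be the set of points of $A$ near which $\theta|_A$ is not $C^1$, so that $\dim E<d$. Let $E_a$ be the set of $x\in A\setminus E$ at which $d\varphi_a$ lies in the span of the $\omega_j$ on $T_xA$. For fixed $x$, this condition confines $a$ to an affine subspace of dimension $n-d+q$. So $\{(x,a):x\in E_a\}$ has dimension at most $n+q$, and $\dim E_a\le q<d$ for some $a$. Every component of $M$ meets $E\cup E_a$. We conclude by applying the inductive hypothesis to this set.
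\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closure}]
Let $\cX_{\cF,D}$ consist of the sets in $\Omega^0_{\cF,D}$ and the Rolle leaves of forms in $\Omega^0_{\cF,D}$. A cylinder $\R^a\times L\times\R^b$ over a Rolle leaf is a Rolle leaf. So a basic set is the intersection of a definable set with at most $\cF$ leaves, and $\cX$ is a Khovanskii family by Lemma \ref{lem:rolle}. By Theorem \ref{thm:main}(4), the sets of $\Omega^0$ are tame of controlled complexity.

We show the same for a Rolle leaf $L$ of a form $\omega$ on $U\subset\R^n$. Let $e_1,\dots,e_n$ be the standard basis. Let $V_i$ be the set of $(x,s)$ with $s>0$ such that the segment $[x,x+se_i]$ lies in $U$ and $\omega(e_i)$ does not vanish on it. This is an open set of controlled complexity in $\Omega^0$. Put
\[
O_i=\{(x,s)\in V_i:x+te_i\in L\text{ for some }0<t<s\}.
\]
This set is open, because the segment crosses $L$ transversally. As $L$ is closed in $U$,
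\[
\bd O_i\subset\bd V_i\cup(L\times\R)\cup\{(x,s):x+se_i\in L\}.
\]
The right side is a nowhere dense existential set of controlled complexity. By Theorem \ref{thm:main}(1), $\overline{O_i}$ has controlled complexity. At each point of $L$ some $\omega(e_i)$ is nonzero, so
\[
L=\{x\in U:(x,0)\in\overline{O_i}\text{ for some }i\}.
\]
Hence $L$ has controlled complexity. Theorem \ref{thm:main}(3) now gives the last assertion of the theorem, and in particular a sharp filtration $\Omega^1\ge\Omega^0$ on $\cS_1$.

Iterating, we obtain sharp filtrations $\Omega^i$ on $\cS_i$ with $\Omega^i\le\Omega^{i+1}$. Put $\cX'_{\cF,D}=\bigcup_{i\le\cF}\Omega^i_{\cF,D}$. The members of $\cX'_{\cF,D}$ have controlled complexity in the single filtration $\Omega^\cF$, so $\cX'$ is a Khovanskii family. Also $\Omega^i\le\cX'$ for each $i$. By Theorem \ref{thm:main}(4), the Pfaffian closure is a reduct of $\cS(\cX')$ and each $\Omega^i$ reduces to the filtration of $\cS(\cX')$. Apply Theorem \ref{thm:main}(3).
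\end{proof}

\section{Sharp derivatives in $\pfaff$}\label{sec:der}
From now on $\cX_{\cF,D}$ consists of the graphs of Pfaffian functions of complexity $(\cF,D)$. A basic set is then the graph of a map with Pfaffian components over the zero set of a Pfaffian function on an open box, all of controlled complexity.

By Khovanskii's theorem \cite{Kh}, \cite[Section 3]{GV}, the zero set of a Pfaffian function on $\R^n$ of complexity $(\cF,D)$ has $\poly_\cF(D)$ components. The case of a box reduces to this one by the Pfaffian substitutions $a\pm e^u$ and $a+(b-a)/(1+e^{-u})$. So $\cX$ is a Khovanskii family.

If $f$ is Pfaffian on $B$, the open sets $U_\pm=\{(x,t):x\in B,\ \pm(t-f(x))>0\}$ have their boundaries in $\Gamma_f\cup(\bd B\times\R)$. Thus $\Gamma_f=\overline{U_+}\cap\overline{U_-}\cap(B\times\R)$ is tame of controlled complexity. By Theorem \ref{thm:main}(3), it only remains to prove that $\cT$ has sharp derivatives.

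\begin{lem}\label{lem:subseq}
Let $A_k\subset\R^n$ be nowhere dense sets in $\cT_{\cF,D}$. After passing to a subsequence, there is a closed nowhere dense tame set $A$ of controlled complexity that contains every accumulation point of every sequence $a_k\in A_k$.
\end{lem}
\begin{proof}
The sets $\overline{\tau(A_k)}$ are admissible and nowhere dense. Let $K$ be the limit of a subsequence, and take $A=\tau^{-1}(K)$. Lemmas \ref{lem:adm}(d) and \ref{lem:admdim} apply to $K$.
\end{proof}

\begin{prop}\label{prop:jets}
Let $Z\subset\R^{n+1}$ be a wall of complexity $(\cF,D)$, and let $\beta$ be a multi-index of order $r$. There is a closed nowhere dense set $A\in\cT_{O_\cF(1),\poly_\cF(D,r)}$ that contains the graph of $f^{(\beta)}$ for every $C^r$ function $f$ on an open subset of $\R^n$ with $\Gamma_f\subset Z$.
\end{prop}
\begin{proof}
Assume $Z\ne\emptyset$, and write $p=(x,t)\in\R^n\times\R$.

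\textbf{Step 1: approximating the distance to $Z$.} The set $Z$ is approximated by unions of at most $D$ sets $\varphi_j(\{G_j=0\})$, where $G_j$ and the components of $\varphi_j$ are Pfaffian of controlled complexity on an open box $B_j$. For compact boxes $K_j\subset B_j$, a number $\mu>0$ and vectors $a_j$, put
\[
\Phi_j(p,w)=|p-\varphi_j(w)|^2+\mu G_j(w)^2+\langle a_j,w\rangle,\qquad\rho(p)=\min_j\min_{w\in K_j}\Phi_j(p,w).
\]
The function $\rho$ is continuous and has controlled complexity. Given $k$, choose in turn a fine approximation of $Z$, large boxes $K_j$, a large $\mu$ (using Dini's theorem), and small $a_j$. This gives a function $\rho=\rho_k$ with
\[
|\rho_k-\dist(\cdot,Z)^2|<1/k\quad\text{on }N_1(Z).
\]
We also choose $\eps_k\in(2/k,3/k)$.

\textbf{Step 2: construction of $A$.} Fix $k$. For each $j$ and each relatively open face of $K_j$, including its interior and its vertices, let $w'$ be the free coordinates on the face. Consider the system
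\[
\Psi(x,t,w'):=(\Phi_j-\eps_k,\ \partial\Phi_j/\partial w')=0.
\]
The map $\Psi$ is a submersion in the parameters $(\eps_k,a_j)$. By Sard's theorem we may choose them so that $0$ is a regular value of all these systems. Their solution sets are then $n$-dimensional manifolds. By Sard's theorem again, for almost every $x$ all solutions over $x$ satisfy $J\ne0$, where $J=\det\partial\Psi/\partial(t,w')$.

Near a solution with $J\ne0$, the variables $(t,w')$ are smooth functions of $x$. We differentiate them as in \cite[Section 3]{BNZ2}. By Cramer's rule, $\partial/\partial x_i$ acts as $J^{-1}V_i$, where $V_i$ is a vector field with Pfaffian coefficients of degree $\poly_\cF(D)$ in the same chain. We have
\[
J^{-1}V_i\bigl(H/J^{2s}\bigr)=\bigl(J\,V_iH-2sH\,V_iJ\bigr)/J^{2s+2}.
\]
Hence $t^{(\beta)}=H_\beta/J^{2r}$, with $H_\beta$ Pfaffian of degree $\poly_\cF(D,r)$ in the same chain.

Let $A_k$ be the closure of the set of points $(x,H_\beta/J^{2r})$, taken over all systems and all solutions with $J\ne0$. It lies in $\cT_{O_\cF(1),\poly_\cF(D,r)}$. It is nowhere dense by o-minimality, since only countably many such solutions lie over each $x$. Pass to a subsequence and let $A$ be given by Lemma \ref{lem:subseq}.

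\textbf{Step 3: approximating $f$.} As $A$ is closed, it suffices to find, inside any closed ball in the domain of $f$, a smaller ball over which the graph of $f^{(\beta)}$ lies in $A$. The graph of $f$ over the given ball has dimension at least $n\ge\dim Z$. By Proposition \ref{prop:frontier} it has nonempty interior in $Z$. So there are a smaller closed ball $B$ and an interval $I=[c,c']$ of length less than $1$ such that $c<f<c'$ on $B$ and $Z\cap(B\times I)$ is the graph of $f|_B$.

For large $k$ and all $x\in B$ we have $\rho_k(x,f(x))<\eps_k<\rho_k(x,c')$. We may therefore define
\[
g_k(x)=\max\{t\in I:\rho_k(x,t)=\eps_k\}.
\]
Since $\dist((x,g_k(x)),Z)^2<4/k$, we have $g_k\to f$ pointwise on $B$. The set of points near which $g_k$ is not $C^r$ is nowhere dense, and its complexity is bounded independently of $k$. By Lemma \ref{lem:subseq}, along a further subsequence all the $g_k$ are $C^r$ on one open ball $B'\subset B$.

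Choose definably in $x$ an index $j$ and a point $w(x)\in K_j$ at which the minimum $\rho_k(x,g_k(x))$ is attained. On a dense open subset of $B'$, the index and the face containing $w(x)$ are locally constant and $w$ is continuous. There $(x,g_k(x),w'(x))$ solves $\Psi=0$, and $J\ne0$ for almost every $x$. By the uniqueness part of the implicit function theorem, $(x,g_k^{(\beta)}(x))\in A_k$ for a dense set of $x$, and hence for all $x\in B'$.

\textbf{Step 4: passing to the limit.} Fix $x\in B'$ and a small $h>0$. Let $\Delta_h^\beta$ be the iterated difference quotient with step $h$. The number $\Delta_h^\beta g_k(x)$ is an average of $g_k^{(\beta)}$ over the box $x+\prod_i[0,\beta_ih]$. So it equals $g_k^{(\beta)}(\xi_k)$ for some $\xi_k$ in this box. Letting $k\to\infty$, we find $\xi$ in the box with $(\xi,\Delta_h^\beta f(x))\in A$. Letting $h\to0$, we get $(x,f^{(\beta)}(x))\in A$.
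\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pfaff}]
Let $f:\R^n\to\R$ lie in $\cT_{\cF,D}$, and let $r=|\alpha|$. In this proof \emph{controlled} means of complexity $(O_\cF(1),\poly_\cF(D,r))$.

For each $R$, the closure of $\Gamma_f\cap[-R,R]^{n+1}$ is admissible and nowhere dense. By Lemma \ref{lem:adm}(f) it lies in a wall of complexity independent of $R$. Apply Proposition \ref{prop:jets} to these walls, and then Lemma \ref{lem:subseq} as $R\to\infty$. For each $|\beta|\le r$ we obtain a controlled closed nowhere dense set $A_\beta$ containing $(x,f^{(\beta)}(x))$ whenever $f$ is $C^{|\beta|}$ near $x$.

Apply Proposition \ref{prop:CD} to $\Gamma_f$ and the at most $(r+1)^n$ sets $A_\beta$. Over an open base cell, each of these sets is a union of disjoint graphs of controlled continuous functions, which we again call sections. Remove from each open base cell the points near which one of its sections is not $C^1$. What remains is a controlled dense open set $O\subset\R^n$. By \#CD it has $\poly_\cF(D,r)$ components.

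Let $O'$ be a component of $O$. We claim that $f$ is $C^r$ on $O'$, and that each $f^{(\beta)}$ with $|\beta|\le r$ agrees there with a section. This holds for $\beta=0$. If it holds for all derivatives of order $s<r$, these derivatives are $C^1$, so $f$ is $C^{s+1}$ on $O'$. A derivative $f^{(\beta)}$ of order $s+1$ is then continuous with graph in $A_\beta$, and by connectedness it is a section. This proves the claim. Taking the union over the components, each $f^{(\beta)}|_O$ is controlled.

Let $V$ be the set of points near which $f$ is continuous and every $f^{(\beta)}|_O$, $|\beta|\le r$, extends continuously. It is an intersection of at most $(r+1)^n+1$ controlled sets, so it is controlled. It contains every point near which $f$ is $C^r$, and we check the converse. Suppose that $u$ is continuous on a box, $C^1$ on its intersection with $O$, and that $\partial u/\partial x_i$ extends continuously to $u_i$. The identity
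\[
u(x+se_i)-u(x)=\int_0^su_i(x+te_i)\,dt
\]
holds on the segments that have only finitely many points outside $O$. These are dense, so it holds on all segments of the box. By induction on the order, $f$ is $C^r$ on $V$.

The graph of $f^{(\alpha)}$ is therefore the intersection of $V\times\R$ with the closure of the graph of $f^{(\alpha)}|_O$, and it is controlled. Thus $\cT$ has sharp derivatives. So does the equivalent filtration $\Omega$, and so does its restriction to $\pfaff$.
\end{proof}

\end{document}
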